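# Analytic singularities for $k$-positive currents, and Hessian quotient equations without stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact Kähler manifold, every closed $k$-positive $(1,1)$-current is a limit of currents with analytic singularities, with arbitrarily small loss of $k$-positivity. We prove this analogue of Demailly's regularization theorem for all right-Noetherian polynomials, together with Fujita approximation, a dual description of the pseudoeffective classes, and a Calabi–Yau theorem in big classes. As an application, each Hessian quotient equation has a unique weak solution at the birational minimal slope, with no stability assumption. We also prove the prediction of Datar–Mete–Song that the $J$-flow always converges to this solution. The convergence is smooth outside an analytic subset.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$, with $\int_X\omega^n=1$. Functions are integrated against $\omega^n$. We write $dd^c=i\partial\bar\partial$ and $E_j=\sigma_j/\binom nj$, and $\Gamma_k$ is the Gårding cone. Real $(1,1)$-forms are identified with Hermitian matrices in $\omega$-unitary frames.

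Much is known about classes containing a smooth form with values in $\Gamma_k$, and about limits of such classes. Jin [J] and Ghosh–Jin–Wang–Xu [GJWX] constructed $C^{1,1}$ geodesics between $k$-positive potentials, as the basis of a variational theory of Hessian type equations. Chen–Nie–Xu [CNX] and Fu–Li–Zhang–Zhang [FLZZ1, FLZZ2] treated the stable and semistable cases of these equations.

Beyond the semistable case, singularities are unavoidable. For $k=n$, Demailly's theorem [D] reduces them to analytic ones. For $k<n$ its proof breaks down, because $k$-subharmonic functions are not quasi-plurisubharmonic and can have poles like $-|z|^{2-2n/k}$. We show that the reduction is still possible.

### Definitions

Let $f(t)=\sum_{j\le d}a_jt^j$, with $a_d>0$ and $2\le d\le n$. We assume $f$ is *right-Noetherian*: the largest real roots of its derivatives exist and satisfy
$$r(f)\ge r(f')\ge\dots\ge r(f^{(d-1)}).$$
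Put $F=\sum a_jE_j$. Let $\mathcal C=\mathcal C_f$ be the component of $\{F>0\}\subset\mathbb R^n$ containing large multiples of $(1,\dots,1)$. We use the same notation for Hermitian matrices, through their eigenvalues. The main example is $f=t^k$, where $\mathcal C=\Gamma_k$. In that case we replace the prefix "$f$-" below by "$k$-".

A real $(1,1)$-current $T=T_{ac}+T_{sing}$ with measure coefficients is **$f$-positive** if $T_{ac}\in\overline{\mathcal C}$ a.e. and $T_{sing}$ takes values in the recession cone of $\overline{\mathcal C}$. For $f=t^k$ and $T=\theta+dd^cu$, this says that $u$ is $(\theta,k)$-subharmonic. The current is **strictly** $f$-positive if $T-\delta\omega$ is $f$-positive for some $\delta>0$.

A class $\alpha\in H^{1,1}(X,\mathbb R)$ is **$f$-pseudoeffective** if it contains an $f$-positive current, and **$f$-big** if it contains a strictly $f$-positive one. Following Boucksom [B], set
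$$\operatorname{vol}_f(\alpha)=\sup\Big\{\int_XF(T_{ac}):T\in\alpha\text{ is $f$-positive}\Big\},\qquad \sup\emptyset=0.$$

A closed current $T\ge-C\omega$ has **analytic singularities** if there is a Kähler modification $\pi:Y\to X$, biholomorphic over the complement of an analytic set $Z\subsetneq X$, such that
$$\pi^*T=A+[D].$$
Here $A$ is smooth and $D$ is an effective real divisor with support $\pi^{-1}(Z)$. Such a current is **$f$-good** if it is also strictly $f$-positive. We call $A$ its **moving part**. Writing $\omega$ also for $\pi^*\omega$, put
$$f(A)=\sum a_jA^j\wedge\omega^{n-j},\qquad f'(A)=\sum ja_jA^{j-1}\wedge\omega^{n-j}.$$

### Results

Throughout, $\theta$ is a smooth closed real $(1,1)$-form and $\alpha=[\theta]$.

**Theorem A (regularization).** *Let $\theta+dd^cu$ be $f$-positive. There are $u_j\to u$ in $L^1$ and $\varepsilon_j\to0$ such that $\theta+\varepsilon_j\omega+dd^cu_j$ is strictly $f$-positive with analytic singularities. If $\alpha$ is $f$-big, one can take $\varepsilon_j=0$.*

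In particular, every $k$-big class contains a strictly $k$-positive current that is smooth on a Zariski open set and has logarithmic poles.

**Theorem B (volume and duality).**

1. *$\operatorname{vol}_f(\alpha)=\sup\int_Yf(A)<\infty$, where $A$ ranges over the moving parts of $f$-good currents in $\alpha$.*
2. *$\alpha$ is $f$-big if and only if $\operatorname{vol}_f(\alpha)>0$.*
3. *$\alpha$ is $f$-pseudoeffective if and only if*
$$\int_Y(\pi^*\theta-A)\wedge f'(A)+d\int_Yf(A)\ge0\tag{1.1}$$
*for the moving parts $A$ of all $f$-good currents, in all classes. For $f=t^k$ this reads $\pi^*\alpha\cdot A^{k-1}\cdot\omega^{n-k}\ge0$.*
4. *Let $\alpha$ be $f$-big and let $g\in L^1$ be positive a.e., with $\int g=\operatorname{vol}_f(\alpha)$. There is a unique $f$-positive $T\in\alpha$ with $F(T_{ac})=g$ a.e.*

Now fix $1\le l<k\le n$ and put $\mu=E_l/E_k$ on $\Gamma_k$, with $\mu=+\infty$ on $\partial\Gamma_k$. For a $k$-big class $\alpha$, define the **minimal slope**
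$$\zeta=\inf\frac{\int_YA^l\wedge\omega^{n-l}}{\int_YA^k\wedge\omega^{n-k}},$$
where $A$ ranges over the moving parts of $k$-good currents in $\alpha$. For $(k,l)=(n,n-1)$ this is, up to normalization, the minimal slope of Datar–Mete–Song [DMS].

**Theorem C (quotient equations).** *Let $\alpha$ be $k$-big. Then $\zeta>0$, and there is exactly one $k$-positive current $T_*\in\alpha$ with $\mu(T_{*,ac})\le\zeta$ a.e. It satisfies*
$$T_{*,ac}^{\,l}\wedge\omega^{n-l}=\zeta\,T_{*,ac}^{\,k}\wedge\omega^{n-k}\quad\text{a.e.}$$

**Theorem D (flows).** *Let $\chi_t=\theta+dd^c\varphi_t\in\Gamma_k$ be a smooth solution of $\partial_t\varphi=-\mu(\chi_t)$ for $t\in[0,\infty)$. Then $\chi_t\to T_*$ weakly and $\mu(\chi_t)\to\zeta$ in $L^1$.*

*For $(k,l)=(n,n-1)$ this is the $J$-flow, which exists for all time from any Kähler metric [Ch]. In this case the convergence is in $C^\infty_{loc}(X\setminus Z)$, for an analytic set $Z\subsetneq X$ independent of the initial metric.*

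### Previous results

For $f=t^n$, Theorem A is due to Demailly [D]. Theorem B is then due to Boucksom [B], to [BDPP], [BEGZ], and to Witt Nyström [WN] and Tosatti [T].

For $k<n$, Lu–Nguyen [LN] proved smooth approximation in the class $[\omega]$. The strongest results I know in other classes are those of Fu–Li–Zhang–Zhang. They construct $f$-good currents in semistable classes of positive mass, and they regularize $f$-positive currents that are assumed to satisfy $T\ge-C\omega$. They state the regularization of general $f$-positive currents as an open problem [FLZZ2, §2.2]. Theorem A solves it, with convergence in $L^1$.

For the $J$-equation, Liu [Liu] proved the conjecture of [DMS] that there is a unique solution at the minimal slope, and showed that it is smooth outside an analytic set. To my knowledge, Theorem C is new for the other quotient equations in general unstable classes.

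Convergence of the $J$-flow was known in the stable case [SW], in the semistable case as currents [M], and in unstable examples with symmetry [DMS]. Theorem D proves the convergence predicted in [DMS, §1.2] in every dimension.

I do not claim monotone convergence in Theorem A. For $k<n$, I do not prove smoothness of $T_*$ or long-time existence of the flow.

### Method

We do not regularize $u$ directly. Instead we study the volume defined by good currents alone. It satisfies a Morse inequality, and hence an orthogonality relation. Orthogonality shows that no $f$-positive current, however singular, has larger volume. A fixed point argument then turns equality of the two volumes into density of the good currents.

## 2. Preliminaries

Besides classical results, we use the following three facts. For $I\subset\{1,\dots,n\}$ write $\partial_I=\prod_{i\in I}\partial/\partial\lambda_i$.

- **(P1)** $\mathcal C=\{\lambda:\partial_IF(\lambda)>0\text{ for all }|I|\le d\}$.
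- **(P2)** The set of matrices $\mathcal C$ is convex, $F^{1/d}$ is concave on it, and $\mathcal C+a\,\mathrm{Id}\subset\Gamma_d$ for some constant $a$.
- **(P3)** Suppose $d=n$. On a compact Kähler manifold, let $\chi_0$ be a smooth closed form with values in $\mathcal C$. Let $h>0$ be smooth, with $\int h\,\omega^n=\int f(\chi_0)$. Then some smooth $\chi\in[\chi_0]$ with values in $\mathcal C$ satisfies $F(\chi)=h$.

For $f=t^k$, (P1) and (P2) go back to Gårding. In general they are due to Lin [L1] and Fang–Ma [FM]; see [FLZZ2, §2.1]. Fact (P3) is [L2, Theorem 1.4] applied to $f-h(x)$; see also [FLZZ1, §2].

By (P1) and Taylor's formula, $\mathcal C$ is stable under adding semipositive matrices, and $F$ is strictly increasing on it. Moreover, $\overline{\mathcal C}+\delta\,\mathrm{Id}\subset\mathcal C$, and $F\ge a_d\delta^d$ on this set. If $\chi\in\mathcal C$, the $(n-1,n-1)$-form $f'(\chi)$ is strictly positive.

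By (P2), potentials of $f$-positive currents in $\alpha$ satisfy $\Delta u\ge-C$. Those with $\int u=0$ are therefore uniformly bounded above, bounded in $W^{1,1}$, and relatively compact in $L^1$.

**Lemma 2.1.** *On an open set, let $T_j\to T$ weakly, where $T_j$ is $f$-positive with respect to $\omega_j$ and $\omega_j\to\omega$ smoothly. Then $T$ is $f$-positive.*

*Let $G\ge0$ be continuous, concave and unitarily invariant on $\overline{\mathcal C}$. If $h\in L^1_{loc}$ satisfies $\liminf\int\rho\,G(T_{j,ac})\ge\int\rho h$ for all test functions $\rho\ge0$, then $G(T_{ac})\ge h$ a.e. In particular, $G(T_{ac})\ge\liminf G(T_{j,ac})$ a.e.*

*Proof.* Work in a local unitary frame and write $\overline{\mathcal C}$ as an intersection of half-spaces. This shows that $f$-positivity is equivalent to $\int\rho T\in\overline{\mathcal C}$ for all test functions $\rho\ge0$ of integral one. That condition forces measure coefficients, because $|B|\le\operatorname{tr}B$ on $\overline\Gamma_2$. It also passes to limits.

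Since $G$ is concave and nonnegative, it is nondecreasing in recession directions. Jensen's inequality therefore gives $G(\int\rho T_j)\ge\int\rho\,G(T_{j,ac})$. Let $j\to\infty$ and apply Lebesgue's differentiation theorem. The last assertion follows from Fatou's lemma. ∎

**Lemma 2.2.** *Let $S=\theta+dd^cu$ and $T=\theta+dd^cw$ be $f$-positive. Then so are $\theta+dd^c\max(u,w)$ and $\theta+dd^c\log(e^u+e^w)$.*

*The absolutely continuous part of the first is $S_{ac}$ a.e. on $\{u>w\}$, and $T_{ac}$ a.e. elsewhere. That of the second is*
$$\sigma S_{ac}+(1-\sigma)T_{ac}+\sigma(1-\sigma)\,i\partial(u-w)\wedge\bar\partial(u-w),\qquad\sigma=\frac{e^u}{e^u+e^w}.\tag{2.1}$$

*Proof.* The trace is bounded below on $\mathcal C$, so $\overline{\mathcal C}$ is cut out by inequalities $\operatorname{tr}(QB)\ge c$ with $Q$ positive definite. Thus $f$-positivity means that the potential is locally a subsolution of a family of linear elliptic equations with smooth coefficients and no zeroth order term. Both operations preserve such subsolutions.

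A function whose Laplacian is a measure has a second order Taylor expansion in the $L^1$ sense at almost every point [ABC]. Mollifying shows that $dd^c$ of this polynomial equals the absolutely continuous part of $dd^c$ of the function, a.e. The formulas follow from the uniqueness of approximate Taylor polynomials at density points, and the chain rule. ∎

The next observation is the truncation lemma of [FLZZ2].

**Lemma 2.3.** *Let $K\subset\mathbb R^n$ and $\varepsilon,M>0$. There is a finite set $\Lambda\subset K$ such that every $\lambda\in K+\varepsilon(1,\dots,1)$ with all $\lambda_i\ge-M$ dominates an element of $\Lambda$ coordinatewise.*

*Proof.* The open sets $\{\lambda:\lambda_i>b_i\ \forall i\}$, for $b\in K$, cover the closure of the set of these $\lambda$ in the compact space $[-M,\infty]^n$. ∎

We use the convex form of Lamari's lemma from [T] and [FLZZ1].

**Lemma 2.4.** *Let $\mathcal K$ be a nonempty, convex, weakly closed set of $f$-positive currents, which need not be $d$-closed. Assume $\mathcal K$ is stable under adding positive currents and contains no current $\theta+dd^cu$. Then there is a smooth $(n-1,n-1)$-form $\Theta_0\ge0$ with $dd^c\Theta_0=0$ such that, for all small $\varepsilon\ge0$, the form $\Theta=\Theta_0+\varepsilon\omega^{n-1}$ satisfies*
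$$\int\theta\wedge\Theta<\inf_{S\in\mathcal K}\int S\wedge\Theta .$$

*Proof.* The space $dd^c\mathcal D'$ is weakly closed by Hodge theory. Suppose a net $S_i+dd^cu_i$ converges, with $S_i\in\mathcal K$. Then $\int S_i\wedge\omega^{n-1}$ converges. By (P2) the masses of the $S_i$ are eventually bounded, so a subnet converges in $\mathcal K$. Hence $\mathcal K+dd^c\mathcal D'$ is closed.

By Hahn–Banach, a smooth form $\Theta_0$ separates this set strictly from $\theta$. Finiteness of the infimum forces $dd^c\Theta_0=0$ and $\Theta_0\ge0$. The inequality persists for small $\varepsilon$, since $\int S\wedge\omega^{n-1}$ is bounded below on $\mathcal K$. ∎

Following [CNX], we raise the degree of $f$ to $n$. We need a quantitative form of their cone inclusion, related to the dominance theorems of [L1, FM].

**Lemma 2.5.** *Let $L>\max(0,-r(f^{(d-1)}))$ and $p(t)=(1+t/L)^{n-d}f(t)$. Define $P$ from $p$ as $F$ is defined from $f$.*

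1. *The polynomial $p$ is right-Noetherian, and $\lambda_i>-L$ on $\mathcal C_p$.*
2. *A given finite subset of $\mathcal C_f$ lies in $\mathcal C_p$ for all large $L$.*
3. *We have $\mathcal C_p\subset\mathcal C_f$. If $\lambda\in\mathcal C_p$, $s>r(f)$ and $P(\lambda)\ge p(s)$, then $F(\lambda)\ge f(s)$.*

*Proof.* Note that $\partial_IP$ is a positive multiple of the polarization of $p^{(|I|)}$ in the variables outside $I$.

(1) Put $r_j=r(f^{(j)})$ and $\tilde f=(t+L)f$, so that $\tilde f^{(j)}=(t+L)f^{(j)}+jf^{(j-1)}$. For $1\le j<d$, this is positive for $t>r_{j-1}$ and nonpositive at $r_j$. Hence $r(\tilde f^{(j)})\in[r_j,r_{j-1}]$. Also $r(\tilde f)=r_0$ and $r(\tilde f^{(d)})\in(-L,r_{d-1})$.

By iteration, $p$ is right-Noetherian, with
$$r(p)=r_0,\qquad r(p^{(j)})\ge r_j\ \ (j<d),\qquad r(p^{(n-1)})>-L.$$
The bound on $\lambda_i$ follows from (P1) with $|I|=n-1$.

(2) As $L\to\infty$, we have $p^{(j)}\to f^{(j)}$ for $j\le d$. For $d<j\le n$, the polynomial $L^{j-d}p^{(j)}$ tends to a positive constant. Apply (P1).

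(3) Fix $\varepsilon>0$ and $N\ge s$. Minimize $\Phi=F+\varepsilon\prod(\lambda_i+L)$ on the compact set
$$\{\lambda\in\mathcal C_p:P(\lambda)\ge p(s),\ \lambda_i\le N\ \forall i\}.$$
Choose a minimizer with as many coordinates equal to $N$ as possible.

Suppose it has two coordinates $x<y<N$. With the others fixed, $P=b(x-x_0)(y-x_0)+c$, where $b>0$ and $x,y>x_0$ by (P1). The branch of the level hyperbola through $(x,y)$ stays in $\mathcal C_p$, by connectedness. Along it $\Phi$ is an affine function of $x+y$, and $x+y$ is a local coordinate where $x\ne y$. Minimality makes $\Phi$ constant on the branch. Moving along it until $y=N$ contradicts our choice.

So the minimizer has $j$ coordinates equal to $N$, and the others equal to one number $x$. If $j=n$ or $x\ge s$, then $\Phi\ge f(s)$ by monotonicity of $F$.

Otherwise (P1) gives $p^{(i)}(x)>0$ for $j\le i\le n$, so $r(p^{(j)})<x<s$. Here $j\neq0$, since $j=0$ would give $P=p(x)<p(s)$. Also $f^{(j)}(x)\ge0$ and $x+L\ge r(p^{(n-1)})+L>0$. Hence $\Phi\ge c\varepsilon N^j-CN^{j-1}$, with $c,C>0$ independent of $N$.

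Thus the minimum is at least $f(s)$ for all large $N$. Let $N\to\infty$ and then $\varepsilon\to0$. Finally, letting $s\downarrow r(f)$ shows that $F>0$ on the connected set $\mathcal C_p$, so $\mathcal C_p\subset\mathcal C_f$. ∎

## 3. Currents that are bounded below

The following lemma comes from [Liu] and [FLZZ2, §2.2]. We need it for a variable $g$, so we include their argument.

**Lemma 3.1.** *Let $R=\theta+dd^cu\ge-L\omega$ be $f$-positive, with $F(R_{ac})\ge g$ for a continuous $g>0$. For each $\varepsilon>0$ there is $R'\in\alpha$ with analytic singularities such that $R'+\varepsilon\omega$ is $f$-positive and $F(R'_{ac}+\varepsilon\omega)\ge g-\varepsilon$.*

*Proof.* Near a given point choose a constant $c>0$ with $c\le g\le c+\varepsilon$. Let $K=\{B\in\mathcal C:F(B)\ge c\}$, a closed convex set. By Lemma 2.3, truncating the eigenvalues of $R_{ac}+\varepsilon\omega$ at a large constant gives a bounded measurable form $\gamma\le R+\varepsilon\omega$ with values in $K$.

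Take a coordinate ball $V$ so small that $\bar\gamma+\varepsilon\omega(x)\in K$ at each $x\in V$, for every average $\bar\gamma$ of the coordinate matrices of $\gamma$ over $V$. Let $s$ be a local potential of $\theta+\varepsilon\omega+b\,dd^c|z|^2$, with $b$ large. Let $B_\nu$ be the Bergman kernel function of $V$ for the weight $e^{-\nu(u+s)}$, and put
$$w_\nu=\nu^{-1}\log B_\nu-s.$$

Fix $x$ with $B_\nu(x)>0$. Let $e_x$ be the reproducing kernel at $x$, normalized to have norm one. Put $dm_x=|e_x|^2e^{-\nu(u+s)}dV$ and $H=\nu^{-1}dd^c\log B_\nu(x)$. For a linear form $\ell$, test the extremal characterization of the Bergman metric with $\ell(z-x)e_x$. This gives
$$|\ell(\xi)|^2\le\nu H(\xi,\bar\xi)\,\|\ell(z-x)e_x\|^2 .$$
The function $\overline{\ell(z-x)}\,e_x$ has the same norm and is orthogonal to the holomorphic functions. By Hörmander's estimate, its squared norm is at most $\nu^{-1}\int|\ell|^2_{(b\,\mathrm{Id}+\gamma)^{-1}}dm_x$. Therefore
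$$H\ge\Big(\int(b\,\mathrm{Id}+\gamma)^{-1}dm_x\Big)^{-1}=b\,\mathrm{Id}+\int\gamma\,dm_x+O(1/b).$$
For a large $b$ independent of $\nu$, we get $\theta+3\varepsilon\omega+dd^cw_\nu\in K$ away from the poles.

Now glue as in [D]. Choose finitely many such balls $V_i\Supset U_i\Supset U_i'$, with the $U_i'$ covering $X$. On $U_i\cap U_j$ we have $|w_{i,\nu}-w_{j,\nu}|=O(\log\nu/\nu)$. Indeed, on a ball of radius $\nu^{-1/2}$ about $x$, the function $\nu(s_i-s_j)$ is pluriharmonic up to $O(1)$. Cutting off there and solving $\bar\partial$ with the extra weight $|z-x|^{-2n}$ transfers extremal functions between the charts, at the cost of a factor $O(\nu^{n+1})$.

Take smooth functions $\rho_i\le0$, equal to $0$ on $U_i'$ and to $-1$ near $\partial U_i$. Let $u_\nu$ be the regularized maximum, with parameter $\nu^{-1/2}/4$, of the functions $w_{i,\nu}+\nu^{-1/2}\rho_i$. For large $\nu$ it is globally defined and quasi-psh. By convexity, away from the poles, $\theta+4\varepsilon\omega+dd^cu_\nu$ lies in $\mathcal C$ and has $F\ge g-\varepsilon$.

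Each local Bergman space generates the multiplier ideal $\mathcal I(\nu u)$. On a log resolution of this ideal, all the $w_{i,\nu}$ therefore have the same divisorial pole and a smooth remainder. The same holds for $u_\nu$. Rename $\varepsilon$. ∎

## 4. A Morse inequality and orthogonality

In Sections 4 and 5, "good" means $f$-good. The good currents in a class form a convex set, as one sees on a common resolution. For a good current $T$, put
$$m(T)=\int_Yf(A)=\int_XF(T_{ac}),\qquad m'(T)=\int_Yf'(A)\wedge\omega,\qquad e(T)=\int_Df'(A)\ge0 .$$
Let $v(\alpha)$ be the supremum of $m(T)$ over good $T\in\alpha$, with $v(\alpha)=0$ if there are none.

**Lemma 4.1.** *Suppose $-b\omega\le\theta\le b\omega$. For every good $T\in\alpha$ and $i+j\le d$,*
$$\Big|\int_YA^i\wedge\pi^*\theta^j\wedge\omega^{n-i-j}\Big|\le C(b,f).$$
*In particular, $v(\alpha)<\infty$.*

*Proof.* Take $a\ge0$ in (P2) and put $\hat A=A+a\omega$. For $i<d$, the closed form $\hat A^i\wedge\omega^{n-1-i}$ is semipositive. Since $D$ is effective,
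$$0\le\int\hat A^{i+1}\wedge\omega^{n-1-i}\le\int(\pi^*\theta+a\omega)\wedge\hat A^i\wedge\omega^{n-1-i}\le(a+b)\int\hat A^i\wedge\omega^{n-i}.$$
Now expand the given integral in $\hat A$, $\theta+b\omega$ and $\omega$. Each term is bounded by Gårding's positivity of mixed products, because $0\le\theta+b\omega\le2b\omega$. ∎

The next proof combines the Cauchy–Schwarz argument of Chiose and Popovici [Chi, P] with convex duality, as in [T] and [FLZZ1]. It is important that the lower bound $-L\omega$ survives as the metric on $Y$ degenerates.

**Proposition 4.2.** *Let $T\in\alpha$ be good, let $t\ge0$, and let $g>0$ be smooth on $X$, with*
$$\int g<m(T)-t\,m'(T).$$

*(a) For some $L$ there is a closed current $R_0\ge-L\omega$ on $Y$, in the class $[A]-t[\omega]$, with $R_{0,ac}\in\overline{\mathcal C}$ and $F(R_{0,ac})\ge g$ a.e.*

*(b) There is a good current $T'\in\alpha-t[\omega]$ with $F(T'_{ac})\ge g$.*

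*Proof.* (a) **Choice of constants.** By Lemma 2.3, there is a finite set $\Lambda\subset\mathcal C$ such that the eigenvalue vector of $T$ at any point of $X\setminus Z$ dominates an element of $\Lambda$. Let $N$ exceed all coordinates of elements of $\Lambda$.

By Lemma 2.5, we can fix a small $\varepsilon>0$ and then a large $L$ so that:

- $\Lambda\subset\mathcal C_p$;
- for every $x\in X$, if $\lambda\in\mathcal C_p$ and $P(\lambda)\ge(1+\varepsilon)g(x)$, then $F(\lambda)\ge g(x)$;
- $\int_Yp(A)-(1+\varepsilon)\int g>t\int_Yp'(A)\wedge\omega$.

Fix a Kähler form $\kappa$ on $Y$. For $\eta>0$ set
$$\omega_\eta=\omega+\eta\kappa,\qquad A_\eta=A+N\eta\kappa .$$
By the min–max principle, the ordered eigenvalues of $A_\eta$ relative to $\omega_\eta$ are at least $\min(\lambda_i(T),N)$ over $X\setminus Z$. So they dominate an element of $\Lambda$, and by continuity this holds on all of $Y$. Hence $A_\eta$ has values in $\mathcal C_p$ relative to $\omega_\eta$.

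**The estimate on $(Y,\omega_\eta)$.** In this step all operators and integrals refer to $\omega_\eta$. For small $\eta$, the numbers
$$c_0=\int p(A_\eta)-(1+\varepsilon)\int g,\qquad c_1=\int p'(A_\eta)\wedge\omega_\eta>0$$
satisfy $c_0>tc_1$. Let $\mathcal K$ be the set of $f$-positive currents $S\ge-L\omega_\eta$ on $Y$ with $F(S_{ac})\ge g$. It is convex, and it is weakly closed by Lemma 2.1.

Let $\Theta>0$ be any smooth $dd^c$-closed $(n-1,n-1)$-form. Write $\omega_\eta\wedge\Theta=\gamma\,\omega_\eta^n$, and scale $\Theta$ so that $\int\gamma=1$. By (P3), there is $\chi\in[A_\eta]$ with values in $\mathcal C_p$ and
$$P(\chi)=(1+\varepsilon)g+c_0\gamma .$$
Put $P_1=\sum_i\partial_iP(\chi)$, so that $\int P_1=c_1$. Define
$$\tau=\frac{c_0\gamma}{P_1},\qquad S=\chi-\tau\omega_\eta .$$

At each point, $s\mapsto P(\chi-s\omega_\eta)$ is convex as long as $\chi-s\omega_\eta\in\mathcal C_p$, by (P1). For such $s\le\tau$, it is at least $P(\chi)-sP_1\ge(1+\varepsilon)g>0$. So the segment from $\chi$ to $S$ never leaves $\mathcal C_p$. Our choice of $L$ then gives $S\in\mathcal K$.

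By Cauchy–Schwarz, $\int\tau\gamma=c_0\int\gamma^2/P_1\ge c_0/c_1>t$. Therefore
$$\int S\wedge\Theta\le\int(A_\eta-t\omega_\eta)\wedge\Theta .$$
Since $\Theta$ was arbitrary, Lemma 2.4 gives a closed current $R_\eta\in\mathcal K$ in the class $[A_\eta-t\omega_\eta]$.

**The limit.** The currents $R_\eta+L\omega_\eta$ are positive and have bounded classes. Let $R_0$ be a weak limit point of $R_\eta$ as $\eta\to0$. Lemma 2.1, applied over $X\setminus Z$, proves (a).

(b) For small $\delta>0$, apply (a) with $t+2\delta$ and $g+\delta$. The current $R=\pi_*(R_0+[D])$ lies in $\alpha-(t+2\delta)[\omega]$ and satisfies $R\ge-L\omega$. Its singular part is therefore positive, so $R$ is $f$-positive. Apply Lemma 3.1 with $\varepsilon=\delta$, and take $T'=R'+2\delta\omega$. ∎

Taking $g$ constant in (b) gives
$$v(\alpha-t[\omega])\ge m(T)-t\,m'(T).\tag{4.1}$$
By Lemma 4.1, it follows that
$$v(\alpha-t[\omega])\ge v(\alpha)-Ct\qquad(t\ge0),\tag{4.2}$$
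with $C$ uniform for $\alpha$ in a bounded set. We deduce orthogonality as in [BDPP].

**Lemma 4.3.** *If $T_j\in\alpha$ are good and $m(T_j)\to v(\alpha)$, then $e(T_j)\to0$.*

*Proof.* Choose $b>0$ with $\theta+b\omega\in\mathcal C$. For good $T\in\alpha$ and $0<s<1$, the current $T_s=(1-s)T+s(\theta+b\omega)$ is good, in the class $\alpha+sb[\omega]$. The form $\pi^*\theta-A$ is cohomologous to $[D]$. Hence (4.1) gives
$$v(\alpha)\ge m(T_s)-sb\,m'(T_s)\ge m(T)+s\,e(T)-Cs^2 .$$
By Lemma 4.1, $C$ is independent of $T$. Thus $\limsup e(T_j)\le Cs$ for every $s\in(0,1)$. ∎

## 5. Proofs of Theorems A and B

We first compare good currents with arbitrary $f$-positive ones. No lower bound on the current $S$ below is needed.

**Lemma 5.1.** *Let $S=\theta+dd^cu$ be $f$-positive, and let $T$ be a good current in any class. Then*
$$d\int_XF(T_{ac})^{1-\frac1d}F(S_{ac})^{\frac1d}\le\int_Y(\pi^*\theta-A)\wedge f'(A)+d\,m(T).$$
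*If $T\in\alpha$, the right side equals $e(T)+d\,m(T)$.*

*Proof.* The form $\Omega=f'(A)$ is smooth, closed and semipositive on $Y$. It is strictly positive on $Y^\circ=Y\setminus\operatorname{supp}D\cong X\setminus Z$. Put $\beta_0=(\pi^*\theta-A)\wedge\Omega+d\cdot f(A)$, a smooth form of top degree on $Y$.

On $Y^\circ$ we have $S_{sing}\wedge\Omega\ge0$, because $F$ is nondecreasing in recession directions. Concavity of $F^{1/d}$ then gives
$$dd^cu\wedge\Omega+\beta_0\ge d\cdot F(T_{ac})^{1-\frac1d}F(S_{ac})^{\frac1d}\,\omega^n\quad\text{on }Y^\circ .$$
It remains to show that the left side has mass at most $\int_Y\beta_0$.

Choose a volume form $\beta\ge\beta_0$ on $Y$. Choose a smooth function $\rho$ on $Y^\circ$, tending to $-\infty$ along $D$, with $dd^c\rho\ge-\kappa$ for a Kähler form $\kappa$. Since $u$ is bounded above, the function
$$w=\max(u+\varepsilon\rho,-j)$$
is constant near $D$. The operator $w\mapsto dd^cw\wedge\Omega$ is elliptic on $Y^\circ$, and a maximum of subsolutions is a subsolution. So
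$$dd^cw\wedge\Omega+\beta+\varepsilon\kappa\wedge\Omega\ge0 .$$
By Stokes' theorem, this measure has mass $\int\beta+\varepsilon\int\kappa\wedge\Omega$.

Let $j\to\infty$ and then $\varepsilon\to0$. By lower semicontinuity, the mass of $dd^cu\wedge\Omega+\beta$ on $Y^\circ$ is at most $\int\beta$. Subtract $\beta-\beta_0$. ∎

### Proof of Theorem B(1) and B(2)

Clearly $v\le\operatorname{vol}_f$.

First suppose $v=v(\alpha)>0$, and let $S\in\alpha$ be $f$-positive. Take any smooth $g>0$ with $\int g=v$. Proposition 4.2(b) with $t=0$ gives good currents $T_j\in\alpha$ with $F(T_{j,ac})\ge(1-1/j)g$. Then $m(T_j)\to v$, so Lemmas 4.3 and 5.1 give
$$\int g^{1-\frac1d}F(S_{ac})^{\frac1d}\le v .$$
By $L^d$ duality, the supremum of the left side over all such $g$ is $v^{1-1/d}\big(\int F(S_{ac})\big)^{1/d}$. Hence $\int F(S_{ac})\le v$. We have proved
$$v(\alpha)>0\ \Longrightarrow\ v(\alpha)=\operatorname{vol}_f(\alpha).\tag{5.1}$$

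Now suppose only that $\operatorname{vol}_f(\alpha)>c>0$, and put $\alpha_t=\alpha+t[\omega]$. For a large $t_1$, the class $\alpha_{t_1}$ contains a smooth form in $\mathcal C$, so $v(\alpha_{t_1})>0$. Whenever $0\le t\le t_1$ and $v(\alpha_t)>0$, (5.1) gives
$$v(\alpha_t)=\operatorname{vol}_f(\alpha_t)\ge\operatorname{vol}_f(\alpha)>c .$$
By (4.2), $v(\alpha_{t-s})>0$ for $0\le s\le c/C$, where $C$ is independent of $t$. After finitely many steps we reach $v(\alpha)>0$. Now (5.1) proves (1).

A strictly $f$-positive current has $F(T_{ac})>0$. Conversely, positive volume yields a good current by (1). This proves (2). ∎

If $\theta$ itself has values in $\mathcal C$, then
$$\operatorname{vol}_f(\alpha)=\int_Xf(\theta).\tag{5.2}$$
Indeed, $\theta$ is good, and every good $T\in\alpha$ satisfies
$$\int_Xf(\theta)-m(T)=\int_0^1\!\!\int_Df'\big((1-s)A+s\pi^*\theta\big)\,ds\ge0.$$

### Proof of Theorem B(3)

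Necessity is Lemma 5.1.

Suppose $\alpha$ is not $f$-pseudoeffective, and let $t_0=\inf\{t:\alpha_t\text{ is $f$-big}\}$. By compactness and Lemma 2.1, $t_0>0$. The class $\alpha_{t_0}$ is not $f$-big, so (4.2) shows that $v_t=v(\alpha_t)\to0$ as $t\downarrow t_0$.

Fix $t>t_0$ and choose good $T_j\in\alpha_t$ with $F(T_{j,ac})\ge(1-1/j)v_t$. For these currents, the left side of (1.1) equals
$$e(T_j)-t\,m'(T_j)+d\,m(T_j).$$
Concavity of $F^{1/d}$ along rays in the direction $\mathrm{Id}$ gives $\sum_i\partial_iF\ge cF^{1-1/d}$ on $\mathcal C$, with $c=d\,a_d^{1/d}$. By Lemma 4.3, the upper limit of the displayed expression is at most $-t_0c\,v_t^{1-1/d}+d\,v_t$. This is negative for $t$ close to $t_0$, so (1.1) fails. ∎

### Proof of Theorem B(4)

Let $\alpha$ be $f$-big and put $v=\operatorname{vol}_f(\alpha)$. Let $\mathcal A$ be the $L^1$ closure of
$$\Big\{w:\theta+dd^cw\text{ is good},\ \int w=0\Big\}.$$
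This is a nonempty compact convex set of potentials of $f$-positive currents. For $0\le g\in L^1$ with $\int g=v$, put
$$\Sigma(g)=\{w\in\mathcal A:F((\theta+dd^cw)_{ac})\ge g\text{ a.e.}\}.$$
This set is convex. It is also nonempty: choose smooth $g_j>0$ with $\int g_j<v$ and $g_j\to g$ a.e., and apply Proposition 4.2(b) and Lemma 2.1. For $w\in\Sigma(g)$ the inequality is an equality a.e., by the definition of the volume. This proves existence.

Suppose $g>0$ a.e. and that $u,w$ are potentials of two solutions. The form (2.1) has $F\ge g$, with strict inequality wherever $\partial(u-w)\ne0$. The integral of $F$ of this form is at most $v$. So $\partial(u-w)=0$ a.e., and $u-w\in W^{1,1}$ is constant. ∎

### Proof of Theorem A

Replacing $\theta$ by $\theta+\varepsilon\omega$, we may assume that $\alpha$ is $f$-big. By taking convex combinations with a good current, we may assume that $S=\theta+dd^cu$ is strictly $f$-positive. Then $F(S_{ac})\ge2\delta$ for some $\delta>0$, and $2\delta\le v$.

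Fix $b>0$. For $w\in\mathcal A$, there is a unique constant $c(w)$ such that
$$g_w=\delta+b\,(w+c(w)-u)_+$$
has integral $v$. Both $c(w)$ and $g_w\in L^1$ depend continuously on $w$.

The correspondence $w\mapsto\Sigma(g_w)$ on $\mathcal A$ has nonempty convex values. Its graph is closed by Lemma 2.1. The Kakutani–Fan–Glicksberg theorem gives $w\in\Sigma(g_w)$. Put $\tilde w=w+c(w)$.

On $\{u>\tilde w\}$ we have $g_w=\delta$ and $F(S_{ac})\ge2\delta$. By Lemma 2.2,
$$v\ge\int F\big((\theta+dd^c\max(u,\tilde w))_{ac}\big)\ge\int g_w+\delta\int_{\{u>\tilde w\}}\omega^n .$$
Since $\int g_w=v$, we get $u\le\tilde w$ a.e. Consequently
$$\|\tilde w-u\|_{L^1}=\frac{v-\delta}{b}.$$
The function $\tilde w$ is an $L^1$ limit of potentials of good currents. Let $b\to\infty$. ∎

## 6. Proof of Theorem C

Put $q=k-l$ and $G=\mu^{-1/q}$. It is classical that $G$ is concave, homogeneous of degree one, and strictly elliptic on $\Gamma_k$. By Maclaurin's inequalities, $G\le E_k^{1/k}\le E_1$. So $G$ is continuous on $\overline\Gamma_k$ and vanishes on the boundary.

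For $s>0$ let $f_s=st^k-t^l$. It is right-Noetherian, since
$$r(f_s^{(j)})^q=\frac1s\prod_{i<j}\frac{l-i}{k-i}\quad(j\le l),\qquad r(f_s^{(j)})=0\quad(l<j<k).$$
We have $\overline{\mathcal C}_{f_s}=\{\lambda\in\Gamma_k:\mu\le s\}$, with recession cone $\overline\Gamma_k$. So a current is $f_s$-positive exactly when it is $k$-positive and $\mu(T_{ac})\le s$ a.e.

Let $s_0$ be the infimum of those $s$ for which $\alpha$ contains such a current. It is finite because $\alpha$ is $k$-big and $G(B+\delta\,\mathrm{Id})\ge G(B)+\delta$. It is positive because $\int G(T_{ac})\le\alpha\cdot[\omega]^{n-1}$. By compactness and Lemma 2.1, there is an $f_{s_0}$-positive current $T_*\in\alpha$.

**The equation.** If $\operatorname{vol}_{f_{s_0}}(\alpha)$ were positive, Theorem B would give a strictly $f_{s_0}$-positive current. That current would have $G\ge s_0^{-1/q}+\delta$, contradicting the definition of $s_0$. So this volume is zero. Hence every $f_{s_0}$-positive current in $\alpha$ satisfies $\mu(T_{ac})=s_0$ a.e.

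**Uniqueness.** Given two such currents, apply the last conclusion to (2.1). Concavity and strict ellipticity of $G$ give $\partial(u-w)=0$ a.e., so the currents coincide.

**The inequality $\zeta\le s_0$.** For $s>s_0$, the current $T_*$ shows that $\operatorname{vol}_{f_s}(\alpha)>0$. By Theorem B,
$$\alpha\text{ contains an $f_s$-good current for every }s>s_0.\tag{6.1}$$
Such a current is $k$-good, and its moving part has slope less than $s$.

**The inequality $s_0\le\zeta$.** Let $T\in\alpha$ be $k$-good. Put $m_j=\int_YA^j\wedge\omega^{n-j}$ and $s=m_l/m_k$. Suppose that $\alpha$ contains no $f_s$-positive current.

Apply Lemma 2.4, with $\varepsilon>0$, to the set $\mathcal K$ of all $f_s$-positive currents. Since $\mathcal K$ is stable under adding $k$-positive forms, $\Theta_0$ pairs nonnegatively with $\overline\Gamma_k$ at every point. Thus $B\wedge\Theta\ge c|B|\,\omega^n$ for $B\in\overline\Gamma_k$, with $c>0$. It follows that
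$$\gamma(x)=\min\Big\{\frac{B\wedge\Theta(x)}{\omega^n}:B\in\Gamma_k,\ G(B)\ge1\Big\}$$
is positive and continuous. Scale $\Theta$ so that $\int\gamma=m_k$. Gluing approximate minimizers by a partition of unity gives
$$\int\theta\wedge\Theta<\inf_{S\in\mathcal K}\int S\wedge\Theta\le s^{-1/q}m_k.\tag{6.2}$$

Take a smooth $g$ with $0<g<\gamma$. Let $R_0$ be given by Proposition 4.2(a) for the polynomial $t^k$, with parameter $t=0$. Put $R=\pi_*(R_0+[D])\in\alpha$. Then $E_k(R_{ac})\ge g$, and we claim that
$$\int E_l(R_{ac})\le m_l.\tag{6.3}$$

For $l=1$, this follows from positivity of the singular part of $R_0$. For $l\ge2$, fix $\delta>0$. By Lemma 2.3 and the min–max argument in Proposition 4.2, there is $N$ such that, relative to $\omega_\eta$ and for every $\eta>0$:

- the current $R_0+\delta\omega+N\eta\kappa$ is $l$-positive;
- the cohomologous smooth form $A+\delta\omega+N\eta\kappa$ has values in $\Gamma_l$.

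Apply (5.2) on $(Y,\omega_\eta)$ with $f=t^l$. Letting $\eta\to0$ and then $\delta\to0$, Fatou's lemma gives (6.3).

Write $G=G(R_{ac})$. Then $G^{-q}g\le E_l(R_{ac})$. By Hölder's inequality and (6.3),
$$\int\theta\wedge\Theta=\int R\wedge\Theta\ge\int Gg\ge\Big(\int g\Big)^{1+\frac1q}\Big(\int G^{-q}g\Big)^{-\frac1q}\ge\Big(\int g\Big)^{1+\frac1q}m_l^{-\frac1q}.$$
As $g\to\gamma$, the right side tends to $s^{-1/q}m_k$. This contradicts (6.2). Hence $s_0\le s$, and $s_0=\zeta$. ∎

## 7. Proof of Theorem D

Write $\mu=\mu(\chi_t)$, and let $\mathcal L$ be the linearization of $\varphi\mapsto-\mu(\theta+dd^c\varphi)$. It is elliptic, and $(\partial_t-\mathcal L)\mu=0$. Hence $0<\mu\le M$ for a constant $M$.

Put $a(t)=\int\varphi_t$. The functions $\varphi_t-a(t)$ are uniformly bounded above and bounded in $L^1$.

**Step 1: $\limsup_{t\to\infty}a(t)/t\le-\zeta$.** Suppose $a(t_j)/t_j\to-s$. Since $\mu$ is convex,
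$$\mu\Big(\frac1{t_j}\int_0^{t_j}\chi_t\,dt\Big)\le\frac{\varphi_0-\varphi_{t_j}}{t_j}\longrightarrow s\quad\text{in }L^1 .$$
By Lemma 2.1, a subsequence of these time averages converges to a $k$-positive current with $\mu(T_{ac})\le s$. Thus $s\ge s_0=\zeta$.

**Step 2: $\limsup_{t\to\infty}\mu\le\zeta$ a.e.** Let $s\in(\zeta,\zeta+1]$. By (6.1), choose an $f_s$-good current $\theta+dd^c\psi$ with $\psi\le\varphi_0$. Put $w=\varphi+st-\psi$, which tends to $+\infty$ at the poles of $\psi$.

By concavity and homogeneity, the derivative of $G$ at $\chi_t$ in the direction $\theta+dd^c\psi$ is at least $s^{-1/q}$. So, away from the poles,
$$(\partial_t-\mathcal L)w\ge\Psi_s(\mu):=s-(q+1)\mu+q\,\mu^{1+\frac1q}s^{-\frac1q}.$$
By the arithmetic–geometric mean inequality, $\Psi_s(\mu)\ge0$, with equality only at $\mu=s$. Given $\delta>0$, there is therefore $C_\delta>0$, independent of $s$, such that
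$$\mu-s-\delta\le C_\delta\Psi_s(\mu)\qquad(0<\mu\le M).$$

The function $W=t(\mu-s-\delta)-C_\delta w$ then satisfies $(\partial_t-\mathcal L)W\le0$, and $W\le0$ at $t=0$. The maximum principle gives
$$\mu\le s+\delta+C_\delta\,w/t .$$
By Step 1, $\limsup_t\mu\le s+\delta+C_\delta(s-\zeta)$ away from the poles. Let $s\downarrow\zeta$ and then $\delta\downarrow0$, along sequences.

**Step 3: weak convergence.** By Step 2 and Lemma 2.1, every weak limit point of $\chi_t$ as $t\to\infty$ is $f_\zeta$-positive. By Theorem C, $\chi_t\to T_*$.

Put $H_t=\min(G(\chi_t),2\zeta^{-1/q})$. By Lemma 2.1, every weak-$*$ limit point of $H_t$ is at most $G(T_{*,ac})=\zeta^{-1/q}$. By Step 2, $\liminf H_t\ge\zeta^{-1/q}$ a.e. Hence $H_t\to\zeta^{-1/q}$ in $L^1$. Since $\mu\le M$, it follows that $\mu\to\zeta$ in $L^1$. In particular,
$$a'(t)\to-\zeta.\tag{7.1}$$

**Step 4: a barrier for the $J$-flow.** From now on $(k,l)=(n,n-1)$. Then $\mu=\frac1n\sum\lambda_i^{-1}$, where $\lambda_1\ge\dots\ge\lambda_n\ge1/(nM)$ are the eigenvalues of $\chi_t$.

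For small $\varepsilon>0$, the polynomial $f=f_\zeta+\varepsilon$ is right-Noetherian, because $f_\zeta(r(f_\zeta'))<0$. The current $T_*$ is $f$-positive, with $F(T_{*,ac})=\varepsilon$. By Theorem B there is an $f$-good current $\theta+dd^c\psi$. Let $Z$ be its singular set.

By (P1), every $b\in\overline{\mathcal C}_f$ satisfies $b_i\ge1/(n\zeta)$ and $\frac1n\sum_{i\ge2}b_i^{-1}\le\zeta$. By convexity and unitary invariance, the diagonal of a matrix in $\overline{\mathcal C}_f$ also lies in $\overline{\mathcal C}_f$. Strict $f$-positivity therefore gives $\delta>0$ with the following property. In every unitary frame over $X\setminus Z$, the diagonal entries $b_i$ of $\theta+dd^c\psi$ satisfy
$$b_i>0,\qquad\frac1n\sum_{i\ge2}\frac1{b_i}\le\zeta-3\delta.\tag{7.2}$$

**Step 5: estimates.** We adapt [W, SW]. Differentiating the flow twice, in a frame diagonalizing $\chi=\chi_t$, gives
$$(\partial_t-\mathcal L)\operatorname{tr}\chi\le-\frac1n\sum_{i,j,p}\frac{|\nabla_p\chi_{i\bar j}|^2}{\lambda_i^2\lambda_j}+C\operatorname{tr}\chi .$$
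Since $\chi$ is closed, $|\nabla_i\operatorname{tr}\chi|^2\le\operatorname{tr}\chi\sum_j|\nabla_j\chi_{i\bar j}|^2/\lambda_j$. Hence
$$(\partial_t-\mathcal L)\log\operatorname{tr}\chi\le C_0.$$

Now put $w=\varphi-a(t)-\psi$. By (7.1), there is $t_1$ with $-a'(t)\ge\zeta-\delta$ for $t\ge t_1$. For these $t$, (7.2) and the inequality $b/\lambda^2-2/\lambda\ge-1/b$ give
$$(\partial_t-\mathcal L)w=-a'+\frac1n\sum_i\Big(\frac{b_i}{\lambda_i^2}-\frac2{\lambda_i}\Big)\ge2\delta-\frac2{n\lambda_1}.$$

Fix $K>C_0/\delta$ and $t_2>t_1$. At a maximum of $\log\operatorname{tr}\chi-Kw$ on $(X\setminus Z)\times[t_1,t_2]$, either $t=t_1$ or $\lambda_1\le2/(n\delta)$. Consequently
$$\operatorname{tr}\chi\le Ce^{K(w-w_0)},\qquad w_0=\min_{(X\setminus Z)\times[t_1,t_2]}w,\tag{7.3}$$
with $C$ independent of $t_2$.

It remains to bound $w_0$ from below. At a time when this minimum is attained, put $U=e^{-K(w-w_0)}$, extended by zero on $Z$. Then $0\le U\le1$ and $\max U=1$. Since $\Delta w\le\operatorname{tr}\chi$, (7.3) gives $\Delta U\ge-C$. This inequality extends across the polar set $Z$.

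The mean value inequality, on a small ball of fixed radius about a maximum point of $U$, gives $\int U\ge c>0$. So $w\le w_0+C$ on a set of measure at least $c/2$. Since $w$ is uniformly bounded in $L^1$, we conclude that $w_0\ge-C$, independently of $t_2$.

Thus, for all $t\ge t_1$,
$$\psi-C\le\varphi_t-a(t)\le C,\qquad \frac{\omega}{nM}\le\chi_t\le Ce^{-K\psi}\,\omega .$$
The equation is therefore uniformly parabolic on compact subsets of $X\setminus Z$. The Krylov–Safonov, Evans–Krylov and Schauder estimates bound all derivatives of $\chi_t$ there, uniformly in $t$. Together with Step 3, this gives $\chi_t\to T_*$ in $C^\infty_{loc}(X\setminus Z)$. ∎
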